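# The Weighted k-Center Problem in Trees Can Be Solved in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $O(n)$-time algorithm for the weighted $k$-center problem in an $n$-vertex tree, where $k$ is part of the input. Centers may lie anywhere on the tree or be restricted to a given set of vertices. The best previous bound was $O(n\log n)$, due to Wang and Zhang, who suspected it to be optimal. The same method solves the continuous problem, in which every point of the tree must be served, in $O(n\log n)$ time. This improves the $O(n\log^2 n)$ bound of Megiddo, Tamir and Cole.

## 1. Introduction

Let $T$ be a tree with vertex set $V$, $|V|=n$, positive edge lengths, and vertex weights $w(v)\ge 0$. We regard edges as line segments and write $d$ for the distance between points. A set $S$ of allowed locations is given: either all points of $T$ (the *absolute case*) or a nonempty subset of $V$ (the *vertex case*). Given $k\ge1$, the *weighted $k$-center problem* asks for

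$$\lambda^*=\min_{X\subseteq S,\ |X|\le k}\ \max_{v\in V}\ w(v)\,d(v,X)$$

and for a set $X$ attaining it.

### Previous results

| Authors | Locations | Time |
|---|---|---|
| Kariv and Hakimi, 1979 [12] | $T$ or $V$ | $O(n^2\log n)$ |
| Megiddo, Tamir, Zemel and Chandrasekaran, 1981 [16] | $V$ | $O(n\log^2 n)$ |
| Megiddo and Tamir, 1983 [15], with Cole, 1987 [7] | $T$ | $O(n\log^2 n)$ |
| Banik, Bhattacharya, Das, Kameda and Song, 2016 [2] | $T$ | $O(n\log n+k\log^2 n\log(n/k))$ |
| Wang and Zhang, 2018 [18] | $T$ or $V$ | $O(n\log n)$ |

Linear time was known for equal weights (Frederickson [9]), for $k=1$ (Megiddo [14]), for $k=2$ [3], and for every fixed $k$ (Bhattacharya, Das and Dev [4]). For paths, Stout [17] obtained $O(n+k\log n\,(1+\log(n/k)))$.

The existence of a linear-time algorithm for arbitrary $k$ is stated as an open problem in [4]. Wang and Zhang wrote: "although we do not have a proof, we suspect that $\Omega(n\log n)$ is a lower bound of the problem" [18, arXiv version, §1.2].

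### New results

We use the usual real RAM, with arithmetic operations and comparisons.

**Theorem 1.** *The weighted $k$-center problem in a tree can be solved deterministically in $O(n)$ time and space, in both the absolute case and the vertex case. The implied constant does not depend on $k$.*

The *continuous* $k$-center problem asks for the least $\lambda$ such that $k$ balls of radius $\lambda$ cover every point of $T$. Frederickson's linear-time algorithms do not cover this version. The best previous bound for general $k$ is $O(n\log^2 n)$ [15, 7]; see [18, §1.1]. Since $k$ may be far larger than $n$, we allow the floor function for this problem only.

**Theorem 2.** *The optimal radius of the continuous $k$-center problem in a tree can be computed deterministically in $O(n\log n)$ time.*

### Method

We write the greedy feasibility test of Kariv and Hakimi as an expression (§2) and evaluate it by tree contraction [1] (§4). Two new ingredients then give linear time.

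1. The maps that arise during contraction are monotone, and they are piecewise constant except on at most two intervals, where they are the identity. Apart from a logarithmic term, the cost of composing two such maps is paid for by the pieces that disappear (§3). No upper envelopes or sorted matrices are needed.
2. A general scheduling lemma runs this computation at the unknown value $\lambda^*$ with only a constant-factor overhead (§5).

The scheduling lemma builds on Megiddo's parametric search [13], on Cole's idea of letting some comparisons lag behind [7], and on Frederickson's idea of making the feasibility test faster as the search proceeds [9, 10, 11].

Throughout, a computation proceeds in *rounds*. In each round it does some work and then either terminates or submits a batch of comparisons of real numbers. The outcomes are available in the next round. *Time* always means total sequential work, comparisons included.

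## 2. The covering number as an expression

Call $v$ a *demand* if $w(v)>0$; we may assume there is one. Root $T$ and let $D(v)$ be the distance from $v$ to the root. Let $\sigma(v)=d(v,S)$; two traversals compute all these values. Put $\lambda_0=\max_v w(v)\sigma(v)$.

For $\lambda\ge\lambda_0$, let $N(\lambda)$ be the least size of a set $X\subseteq S$ with $d(v,X)\le\lambda/w(v)$ for every demand $v$. Then $\lambda^*\ge\lambda_0$, and $N(\lambda)\le k$ if and only if $\lambda\ge\lambda^*$.

A *state* is a pair $(c,y)\in\mathbb Z\times\mathbb R$. For real $D$, define the commutative operation

$$(c_1,y_1)\oplus_D(c_2,y_2)=\begin{cases}(c_1+c_2-1,\ \max(y_1,y_2))&\text{if } y_1+y_2\le 2D,\\ (c_1+c_2,\ \min(y_1,y_2))&\text{otherwise.}\end{cases}$$

For a vertex $v$ with parent $p$, put $a_v=D(p)-\sigma(p)$ and $b_v=D(v)+\sigma(v)$. In the vertex case, define

$$R_v(c,y)=\begin{cases}(c,b_v)&\text{if } a_v<y\le b_v,\\ (c,y)&\text{otherwise.}\end{cases}$$

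In the absolute case, the maps $R_v$ are omitted everywhere.

For each vertex $v$ whose subtree contains a demand, define $s(v)$ by combining the following states with $\oplus_{D(v)}$, in any fixed order:

- the state $(1,\ D(v)-\lambda/w(v))$, if $v$ is a demand;
- the state $R_u(s(u))$, for each child $u$ whose subtree contains a demand.

**Lemma 1.** *For $\lambda\ge\lambda_0$, the first coordinate of $s(\mathrm{root})$ is $N(\lambda)$. A corresponding set of centers can be found in $O(n)$ time.*

*Proof.* View a state $(c,y)$ at $v$ as a *token* at $v$ with count $c$ and value $z=D(v)-y$.

- If $z\ge0$, the token is a *ball* of radius $z$ around $v$.
- If $z<0$, it is a *facility*, meaning a center that has already been opened. We treat it as lying at distance $d(u,v)+|z|$ from each point $u$.

A point or facility *serves* a ball if it is within the ball's radius of the ball's vertex. A *solution* is a finite set $X\subseteq S$ such that every ball is served by a point of $X$ or by a facility. Let $\mathrm{OPT}$ be the least size of a solution.

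We evaluate the expression bottom-up. We maintain that $|z|\ge\sigma(v)$ for every token, and that

$$N(\lambda)=\mathrm{OPT}+\sum_{\text{tokens}}\bigl(c-[z\ge0]\bigr).\tag{1}$$

Here $[\cdot]$ is the indicator. Both statements hold initially, when each demand $v$ has a ball of radius $\lambda/w(v)$ and count 1.

*Merging two tokens at $v$.* Let their values be $z_1\ge z_2$.

Suppose $z_1+z_2\ge0$. Then the first token is a ball. It either contains the second ball or is served by the second token, so deleting it does not change the solutions. Adding $c_1-1$ to the survivor's count preserves (1).

Suppose $z_1+z_2<0$. Then the second token is a facility, and we claim it is redundant. If $z_1<0$, the first facility is at least as close to every point. If $z_1\ge0$, every solution serves the first ball by a point or facility within distance $z_1<|z_2|$ of $v$. That point or facility serves everything the second token serves. So we delete the second token and add $c_2$ to the survivor's count.

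These two rules are exactly $\oplus_{D(v)}$.

*Moving a token from $v$ to its parent $p$.* At this time it is the only token in the subtree of $v$. Let $\ell=d(v,p)$. Let $A$ consist of the subtree of $v$ and the edge $vp$, without $p$. Every path from another token to $A$ passes through $p$. There are three cases.

(i) $z<0$. Replace the token by a facility at $p$ of value $z-\ell$. Its distance to every ball is unchanged.

(ii) $z\ge\ell+\sigma(p)$. Replace the token by the ball of radius $z-\ell$ around $p$. The new ball is contained in the old one. The two are served by the same facilities and by the same points outside $A$. Suppose a solution serves the old ball by a point $q$ outside the new ball. Then $q\in A$ and $d(p,q)>\sigma(p)$. Replace $q$ by a point of $S$ nearest to $p$. This point serves the new ball and every other ball that $q$ served. Hence $\mathrm{OPT}$ is unchanged.

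(iii) $0\le z<\ell+\sigma(p)$. By the invariant, every facility is at distance at least $\sigma(p)$ from $p$. So the ball is served by no facility and by no point of $S\setminus A$. Every solution therefore contains a point of $S\cap A$ in the ball. We may take this to be such a point $q^*$ nearest to $p$. Open $q^*$, and replace the token by a facility at $p$ of value $-d(p,q^*)$. Then $\mathrm{OPT}$ decreases by one and the sum in (1) increases by one.

Each case preserves $|z|\ge\sigma$. It remains to check that the new state is the one prescribed by the expression.

In cases (i) and (ii), $y$ is unchanged. In the absolute case it is also unchanged in (iii), because $q^*$ lies on $vp$ at distance $z$ from $v$.

In the vertex case, (i) has $y\ge b_v$, (ii) has $y\le a_v$, and (iii) has $a_v<y\le b_v$. In (iii), a point of $S$ nearest to $v$ lies in the ball, hence in the subtree of $v$. Thus $d(p,q^*)=\ell+\sigma(v)$, and the new value of $y$ is $b_v$. So the move applies $R_v$.

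At the end one token remains, and $\mathrm{OPT}=[z\ge0]$. Thus (1) gives $N(\lambda)=c$. A solution after any step, together with the point opened in that step (if any), is a solution before it. So we output the opened points and, if the last token is a ball, a point of $S$ nearest to the root. ∎

## 3. Transfer maps

In §3 and §4, $\lambda$ is a fixed number. Order states lexicographically. A *transfer map* is a nondecreasing map on states of the form

$$F(c,y)=(c+\kappa(y),\ f(y)).$$

A composition of transfer maps is a transfer map.

Each $R_v$ is a transfer map. So is $s\mapsto s\oplus_D(c_2,y_2)$ for a fixed state $(c_2,y_2)$. Indeed, on $\{c\}\times\mathbb R$ this map is nondecreasing, and its values lie between $(c+c_2-1,y_2)$ and $(c+c_2,y_2)$. We call maps of these two kinds *elementary*.

**Lemma 2.** *For a transfer map, $\kappa$ is nondecreasing and takes one value or two consecutive values. The function $f$ is nondecreasing on each level set of $\kappa$. If $\kappa(y')>\kappa(y)$, then $f(y')\le f(y)$.*

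*Proof.* For $y\le y'$ we have $F(0,y)\le F(0,y')\le F(1,y)$. All the statements follow. ∎

### Tables

A *table* for $F$ partitions $\mathbb R$ into nonempty intervals $(\alpha,\beta]$, called *pieces*; the first and last are unbounded. On each piece, $\kappa$ is constant and $f$ is either constant or the identity. We write $|F|$ for the number of pieces in the table.

The elementary maps have tables with at most three pieces:

- The map $s\mapsto s\oplus_D(c_2,y_2)$ has at most one identity piece, with endpoints $y_2$ and $2D-y_2$. On the other two pieces, $f=y_2$.
- The map $R_v$ has the identity pieces $(-\infty,a_v]$ and $(b_v,\infty)$, with one constant piece between them.

A *run* is either a single identity piece or a maximal sequence of consecutive constant pieces with the same $\kappa$. A table is *tame* if it has at most two identity pieces. By Lemma 2, a tame table has at most six runs, and within each run both the endpoints and the values of $f$ are sorted.

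We store $\kappa$ once per run, and we store the pieces of a run in a balanced search tree. Updates use path copying [8], so an existing table is never modified. For lists of length at most $m$, each of the following takes $O(\log m)$ time:

- searching by endpoint or by value;
- extracting a contiguous sublist;
- trimming an end piece;
- concatenating two lists.

Only searching compares real numbers. Conversion between a list and an array takes linear time.

We need the following standard form of merging.

**Lemma 3.** *Let $A$ and $B$ be sorted arrays of total length $m\ge2$. The ranks in $B$ of all elements of $A$ can be found in $O(m)$ time and $O(\log^2m)$ rounds.*

*Proof.* For $j=\lfloor\log_2|A|\rfloor,\dots,0$, simultaneously rank all $A[i]$ for which $i$ is an odd multiple of $2^j$. Use binary search between the known ranks of $A[i-2^j]$ and $A[i+2^j]$, taking $0$ and $|B|$ for indices out of range.

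Stage $j$ takes $O(\log m)$ rounds. It has at most $m/2^j$ searches, whose range lengths sum to at most $m$. A range of length $g$ costs $O(1+\log(1+g))=O(1+j+g/2^j)$. So the stage costs $O((j+1)m/2^j)$, and these costs sum to $O(m)$. ∎

**Lemma 4 (composition).** *Given tame tables $F$ and $G$ with $m=|F|+|G|$, we can compute a table $H$ for $G\circ F$ in $O(\log^2m)$ rounds and $O(\log m+K)$ time, where $K\ge0$ satisfies*

$$|H|\le|F|+|G|-K/2+O(1).\tag{2}$$

*The identity pieces of $H$ are the nonempty intersections of an identity piece of $F$ with an identity piece of $G$.*

*Proof.* Write $F(c,y)=(c+\kappa(y),f(y))$. Divide each run of $F$ into the preimages under $f$ of the runs of $G$. Since $f$ is nondecreasing on a run, this takes $O(1)$ searches and gives at most 36 nonempty *segments*. Each segment $P$ is either a sublist of a constant run or a single, possibly shortened, identity piece. Hence

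$$\sum_P|P|\le|F|+O(1).$$

Let $Q(P)$ be the shortest contiguous list of pieces of $G$ that covers $f(P)$. It lies in one run of $G$ and is found by two searches.

List the segments with the larger value of $\kappa$ first, and from left to right within each value of $\kappa$. By Lemma 2, every value of $f$ on an earlier segment is at most every value on a later one. So each $Q(P)$ begins at or after the last piece of the preceding one. Hence

$$\sum_P|Q(P)|\le|G|+O(1).$$

On a segment $P$, the count increment of $G\circ F$ is the sum of the increments of the two runs involved. Put $Q=Q(P)$. We obtain the pieces of $H$ on $P$ as follows.

1. *$Q$ is an identity piece.* Reuse the list $P$.
2. *$P$ is an identity piece and $Q$ consists of constant pieces.* Reuse the list $Q$, with its ends trimmed to $P$.
3. *Both consist of constant pieces.* Use Lemma 3 to locate all values of $P$ among the pieces of $Q$, in $O(|P|+|Q|)$ time. The pieces of $P$ that land in the same piece of $Q$ are consecutive. Fuse them into one constant piece. At most $\min(|P|,|Q|)\le(|P|+|Q|)/2$ pieces remain.

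Cases 1 and 2 take $O(\log m)$ time. Finally, $O(1)$ concatenations assemble the runs of $H$.

Let $K$ be the sum of $|P|+|Q|$ over the segments in case 3. The time bound and (2) follow. An identity piece is produced exactly when both $P$ and $Q$ are identity pieces. ∎

## 4. Evaluating the expression by contraction

Represent the expression of §2 as a full binary tree $E$ with $O(n)$ nodes. Its leaves hold the initial states, and each internal node is labelled $\oplus_D$ or $R_v$. An $R_v$ node receives a dummy leaf as its second child. Add an output edge above the root.

Every edge carries a table, which is applied to the state passing up that edge. Initially all tables are the identity.

Let $u$ be a node with a leaf child $u'$ and another child $u''$. If $u$ is an $R_v$ node, we always choose $u'$ to be its dummy leaf. To *rake* $u$:

1. Form the elementary map $G_u$. It is either $R_v$ or $s\mapsto s\oplus_D s'$, where $s'$ is the state of $u'$ passed through the table above $u'$.
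2. Delete $u$, $u'$ and the three edges at $u$. Join $u''$ to the former parent of $u$ (or to the output) by an edge with table $F_u\circ G_u\circ F_{u''}$. Here $F_u$ and $F_{u''}$ are the old tables above $u$ and $u''$, and the compositions use Lemma 4.

A rake preserves the value of the expression.

**All tables are tame.** Every table, including the intermediate one in step 2, is a composition of the elementary maps of consecutive nodes on an upward path of $E$. By Lemma 4 and induction, its identity pieces are the nonempty intersections obtained by choosing one identity piece from each factor.

An $\oplus$ factor offers at most one choice. The $R$ factors belong to consecutive edges of $T$. For consecutive factors $R_v$ and $R_p$, where $p$ is the parent of $v$, we have

$$\max(a_v,a_p)\le D(p)\le\min(b_v,b_p).$$

So a nonempty intersection chooses the left piece in every $R$ factor, or the right piece in every $R$ factor. There are thus at most two identity pieces, and Lemma 4 always applies.

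**The contraction plan.** Suppose the current tree has $m\ge2$ leaves. At least $m/2$ nodes have a leaf child, and at least $m/4$ of these have depths of the same parity. These nodes are pairwise nonadjacent, so their rakes use disjoint edges. They form one *level* of the plan. Repeat until one leaf remains.

Each level reduces the number of leaves by a factor of at least $4/3$. The plan depends only on the shape of $E$, and it is computed in advance in $O(n)$ time.

Each rake is a *task*. One final task, on a level of its own, applies the last table to the last leaf and returns $N(\lambda)$. Each task consumes at most three edges, and its *children* are the tasks that created those edges. Every created edge is consumed exactly once, so the tasks form a rooted tree.

Let $h(x)\ge1$ be the level of task $x$. Children have smaller levels than their parent, and level $h$ has $O(n(3/4)^h)$ tasks. We count a task among its own ancestors and descendants.

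**Lemma 5.** *For every $\lambda\ge\lambda_0$:*

*(a) The tasks take $O(n)$ time in total.*

*(b) Task $x$ takes $O(h(x)^2)$ rounds.*

*(c) The tasks may be interleaved arbitrarily, provided each starts after its children finish. Whenever the set $U$ of unfinished tasks is nonempty, $N(\lambda)$ can be computed from the current tables in $O(\sum_{x\in U}h(x))$ time.*

*Proof.* A task of level $h$ has fewer than $3^h$ descendants. By (2), its tables have $O(3^h)$ pieces. Lemma 4 now gives (b). It also shows that task $x$ takes $O(h(x)+K_x)$ time, where $K_x$ is the sum of the quantities $K$ in its compositions.

The total size of the tables on the current edges starts at $O(n)$ and is never negative. By (2), a rake $x$ increases it by at most $O(1)-K_x/2$. Hence $\sum_xK_x=O(n)$. Also $\sum_xh(x)=O(n\sum_hh(3/4)^h)=O(n)$. This proves (a).

For (c), once the children of a rake have finished, its three input edges exist, and no other task consumes them. They are the three edges at its node, so the rake is legal. When it finishes, we update the current tree in $O(1)$ time. Until then its input tables remain intact.

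Thus the current tree always has the same value as $E$. Each of its edges is one of the at most three inputs of some $x\in U$, and the table on that edge can be applied in $O(h(x))$ time. Evaluating the current tree bottom-up gives (c). ∎

## 5. Parametric search with constant overhead

This section does not depend on the center problem.

Suppose we know that an unknown real $\lambda^*$ satisfies $\lambda_1<\lambda^*\le\lambda_2$, where $\lambda_2$ may be $\infty$. Consider a rooted tree of deterministic tasks, each of which may start once its children have finished. The tasks depend on a parameter $\lambda$. They store real numbers as affine functions of $\lambda$, and their control flow depends on $\lambda$ only through comparisons of such numbers.

**Lemma 6 (scheduling).** *Let $M\ge1$ be given. Suppose there are positive integers $\tau(x)$ such that the following hold for every $\lambda\in(\lambda_1,\lambda_2)$.*

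*(A) The tasks take $O(M)$ time in total.*

*(B) Task $x$ takes at most $\tau(x)-\tau'(x)$ rounds, where $\tau'(x)$ is the largest value of $\tau$ on a child of $x$, or $0$ if there is no child. Moreover, $\sum_x\tau(x)^3=O(M)$.*

*(C) Given a partial execution for $\lambda$ with a nonempty set $U$ of unfinished tasks, we can decide whether $\lambda\ge\lambda^*$ in $O(\sum_{x\in U}\tau(x))$ time, without disturbing the execution.*

*Then in $O(M)$ time we can shrink the interval, preserving $\lambda_1<\lambda^*\le\lambda_2$, so that every comparison of the entire computation has the same outcome for all $\lambda\in(\lambda_1,\lambda_2)$.*

*Proof.* A comparison asks for the sign of an affine function. Call it *settled* if the function is identically zero or has no root in the current open interval. Its outcome is then the same throughout the interval, and it can be found in $O(1)$ time. We keep the unsettled comparisons in a *pool*.

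For $t=1,2,\dots$, perform the following *step*.

1. Execute one round of each task that is *ready* at the start of the step. A task is ready if it is unfinished, its children have finished, and it has no comparison in the pool. Add the new unsettled comparisons to the pool. Stop if the root has finished.
2. While the pool has more than $M/t^5$ comparisons, do the following. Find a median $\mu$ of their roots, in linear time [6]. Use (C) to decide whether $\mu\ge\lambda^*$. If so, set $\lambda_2=\mu$; otherwise set $\lambda_1=\mu$. Answer and remove the comparisons that are now settled.

At all times, the work done so far is a valid partial execution for *every* $\lambda$ in the current open interval. This justifies the use of (C), and it proves the conclusion on termination.

By (A), it also shows that the tasks do $O(M)$ work and submit $O(M)$ comparisons in total. Ready tasks are maintained in a queue, using counters for unfinished children and pending comparisons. A waiting task therefore costs nothing. It remains to bound the cost of part 2 and the number of steps.

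*Pool maintenance.* Each test at least halves the pool. So step $t$ makes $O(\log(t+1))$ tests, and its median computations take time linear in the size of the pool at the start of part 2. This pool consists of the new comparisons and, for $t>1$, at most $M/(t-1)^5$ old ones. The total over all steps is $O(M)$.

*Delays.* Call a task *stalled in step $t$* if it has a comparison in the pool at the end of that step. At most $M/t^5$ tasks are stalled in step $t$.

**Claim.** Let $s\ge1$. If no descendant of $x$ is stalled in any of the steps $s,\dots,s+\tau(x)-1$, then $x$ finishes by part 1 of step $s+\tau(x)$.

Every task takes at least one round, so $\tau$ strictly increases towards the root. By induction, the children of $x$ finish by step $s+\tau'(x)$. Then, until it finishes, $x$ is ready in each of the steps $s+\tau'(x)+1,\dots,s+\tau(x)$. By (B), these steps suffice. This proves the claim.

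*Cost of the tests.* Consider a test in step $t$ and an unfinished task $x$ with $\tau(x)\le t/2$. By the claim with $s=\lceil t/2\rceil$, some descendant of $x$ was stalled in one of the steps $\lceil t/2\rceil,\dots,t-1$.

There are at most $t/2$ such steps, and each has at most $M/(t/2)^5$ stalled tasks. Since $\tau$ strictly increases towards the root, each stalled task has at most $t/2$ ancestors with $\tau\le t/2$. Each such ancestor contributes at most $t/2$ to $\sum_{x\in U}\tau(x)$. Therefore

$$\sum_{x\in U}\tau(x)\ \le\ \frac{4M}{t^2}+\sum_{x:\ \tau(x)>t/2}\tau(x).$$

Up to a constant factor, all tests together cost at most

$$\sum_{t\ge1}\frac{M\log(t+1)}{t^2}+\sum_x\tau(x)\sum_{t<2\tau(x)}\log(t+1)=O\Bigl(M+\sum_x\tau(x)^3\Bigr)=O(M).$$

*Number of steps.* Once $t>M^{1/5}$, no task is stalled. By the claim, the root finishes within a further $\tau(\mathrm{root})=O(M^{1/3})$ steps. ∎

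## 6. Proof of Theorem 1

Compute $N(\lambda_0)$ by Lemma 1. If it is at most $k$, then $\lambda^*=\lambda_0$. Otherwise, apply Lemma 6 to the tasks of §4, with $M=n$ and initial interval $(\lambda_0,\infty)$.

The real numbers in the states and tables arise from constants and the leaf values $D(v)-\lambda/w(v)$, by copying and by maps $y\mapsto2D-y$. They are therefore affine in $\lambda$.

Set $\tau(x)=C\,h(x)^3$ for a sufficiently large integer constant $C$. We check the three conditions.

- Condition (A) is Lemma 5(a).
- For (B), a task of level $h$ has $\tau(x)-\tau'(x)\ge C(h^3-(h-1)^3)\ge Ch^2$, which suffices by Lemma 5(b). Also $\sum_x\tau(x)^3=O(n\sum_hh^9(3/4)^h)=O(n)$.
- Condition (C) follows from Lemma 5(c). We substitute the tested value into each affine function as it is read, and compare the resulting count with $k$.

In $O(n)$ time we obtain $\lambda_1<\lambda^*\le\lambda_2$ such that all comparison outcomes are constant on $(\lambda_1,\lambda_2)$. These outcomes determine the integer output, so $N(\lambda)$ is constant on that interval.

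The interval contains values below $\lambda^*$, so this constant exceeds $k$. Hence every point of the interval is below $\lambda^*$, and $\lambda^*=\lambda_2$. One more application of Lemma 1 produces the centers. The space is bounded by the time. ∎

## 7. Proof of Theorem 2

Assume $n\ge2$. For $\lambda>0$, let $N(\lambda)$ now be the least number of balls of radius $\lambda$ that cover $T$.

### The expression

We use the tokens of Lemma 1 with $S=T$, but record a token of value $z$ as the state $(c,y)$ with $y=-z$. Every vertex starts with the state $(1,-\lambda)$, and all merges use $\oplus_0$. Moving up an edge of length $\ell$ applies

$$W_\ell(c,y)=(c+j,\ y+\ell-2\lambda j),$$

where $j$ is the unique integer with $-\lambda<y+\ell-2\lambda j\le\lambda$. All states then satisfy $|y|\le\lambda$.

This is the usual greedy placement of centers at spacing $2\lambda$. To verify that it computes $N(\lambda)$, modify the proof of Lemma 1. Require a solution also to serve the ball of radius $\lambda$ around every edge point that has not yet been traversed. The argument for merging is unchanged. Split each move at the points where $z$ reaches $0$ or $-\lambda$.

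- While $z$ stays nonnegative, anything serving the moved ball also serves the points passed, since initially $z\le\lambda$. So case (ii) applies.
- On leaving a point with $z=0$, case (iii) opens a center there.
- A facility serves all the points it passes while $z\ge-\lambda$. So these points may be discarded in cases (i) and (iii).
- Suppose $z=-\lambda$ at a point $q$ before the upper end of the edge. The facility serves no remaining ball centered away from $q$. The points just above $q$ must be served by finitely many other centers or facilities, and by closedness one of them serves $q$. So we may replace the facility by a ball of radius $\lambda$ at $q$ with count $c+1$. This changes neither the solutions nor the sum in (1).

These operations together apply $W_\ell$ and preserve (1). Thus $N(\lambda)$ is the final count, and it can be computed in $O(n)$ time.

### Removing the floors

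Let $L$ be the total edge length. Each $j$ differs from $\ell/(2\lambda)$ by at most one. The $n$ initial states and the $n-1$ merges together contribute between $1$ and $n$ to the count. Hence

$$|N(\lambda)-L/(2\lambda)|\le2n.$$

We may therefore start with $\lambda_1=L/(2(k+2n+1))$, and with $\lambda_2=L/(2(k-2n))$ if $k>2n$ and $\lambda_2=\infty$ otherwise.

On this interval, $L/(2\lambda)$ varies by at most $4n+1$. For an edge of length $\ell$, the quantity $\ell/(2\lambda)$ is thus an integer for at most $(4n+1)\ell/L+1$ values of $\lambda$. This gives $O(n)$ values over all edges.

Sort these values and binary search among them, in $O(n\log n)$ time. On the resulting open interval, each $\ell/(2\lambda)$ is a non-integer with a fixed floor $q_\ell$. Consequently $j\in\{q_\ell,q_\ell+1\}$, and one affine comparison decides which.

### Tables and running time

Extend $W_\ell$ to all states by first replacing $y$ with the nearest point $\bar y$ of $[-\lambda,\lambda]$. The result is a transfer map. Indeed, it is the nondecreasing map $(c,y)\mapsto2\lambda c+\bar y+\ell$, followed by the inverse of the order isomorphism $\mathbb Z\times(-\lambda,\lambda]\to\mathbb R$ given by $(c,y)\mapsto 2\lambda c+y$.

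We now allow any number of pieces on which $f$ is a translation $y\mapsto y+a$, and we store tables as plain arrays. The table of $W_\ell$ has at most four pieces.

To compose $F$ and $G$, list the pieces of $F$ with the larger $\kappa$ first. By Lemma 2, their images are in sorted order. Rank the endpoints of these images among the breakpoints of $G$, using Lemma 3. Then subdivide each translation piece at the preimages of the breakpoints interior to its image.

Each breakpoint is interior to at most one image. So the result has at most $m=|F|+|G|$ pieces, each a constant or a translation. It is computed in $O(m)$ time and $O(\log^2m)$ rounds, and all its numbers are affine in $\lambda$.

Use the contraction plan of §4, with $W_\ell$ in place of $R_v$. A task with $r$ descendants has tables of size $O(r)$ and takes $O(r)$ time. Tasks on the same level have disjoint sets of descendants, and there are $O(\log n)$ levels. So the total time is $O(n\log n)$.

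Parts (b) and (c) of Lemma 5 hold as before. Lemma 6 with $M=n\log_2 n$, followed by the argument of §6, gives $\lambda^*$ in $O(n\log n)$ time. ∎

We have not tried to optimize constants. Whether the continuous problem can also be solved in linear time remains open.
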